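\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsmath, amsthm, booktabs, array}
\usepackage[a4paper,hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thrm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{ex}{Example}
\newtheorem{rmk}{Remark}
\newtheorem{q}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{C}\mathbf{P}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\Uni}{\mathcal O(\mathcal U)}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\id}{\operatorname{id}}

\begin{document}
\title{Pinned loci and the symplectic isotopy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

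\begin{abstract}
Let $(X,\omega)$ be a closed symplectic $4$-manifold and $A$ a homology class
with $c_1(A)>0$. We prove that any two connected embedded symplectic surfaces in
the class $A$ are symplectically isotopic. In particular, every embedded
symplectic surface in $\CP^2$, of any degree, is symplectically isotopic to a
complex curve. We study compact families of pseudoholomorphic cycles through the
loci of cycles passing through a given point. These loci define a degree modulo
$2$, and we show that a family of odd degree contains every embedded
pseudoholomorphic curve of its class.

MSC classes: 57K43, 53D35, 32Q65.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Symplectic surfaces and complex curves}

Let $(X,\omega)$ be a closed connected symplectic $4$-manifold. A
\emph{symplectic surface} in $X$ is a closed embedded surface on which $\omega$
restricts to an area form; we orient it by this form. Two such surfaces are
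\emph{symplectically isotopic} if they are joined by a smooth family of
symplectic surfaces.

The basic examples are smooth complex curves in a K\"ahler surface. Smooth plane
curves of degree $d$ form the complement of a hypersurface in a projective
space, so they all lie in one isotopy class. The \emph{symplectic isotopy
problem} asks whether $\CP^2$, with the Fubini--Study form, contains any other
class of degree $d$. Gromov \cite{Gr} showed that it does not for $d\le2$,
Sikorav \cite{Sik} for $d=3$, and Shevchishin \cite{Shev} for $d\le6$. The
strongest earlier result known to us is the following.

\begin{thrm}[Siebert--Tian, \cite{ST}]
A symplectic surface of degree at most $17$ in $\CP^2$ is symplectically isotopic
to a complex curve.
\end{thrm}

Siebert and Tian also treat surfaces of degree at most $7$ over the base of an
$S^2$-bundle over $S^2$. See \cite{HI} for related results on ruled surfaces and
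\cite{Star} for a reformulation of the problem. In a general $4$-manifold, one
homology class can carry infinitely many isotopy classes \cite{FS, Sm1}. This
happens already for tori in the rational elliptic surface \cite{EP}, in classes
with $c_1(A)=0$.

The proofs in \cite{Sik, Shev, ST} follow one $J_t$-holomorphic curve along a
path of almost complex structures and analyse its degenerations. The bounds on
the degree come from limits with multiple components. We follow a whole compact
family of curves instead. Then it is enough to know that the degenerate members
have codimension two.

This point of view comes from the work of D\'eev and Rogov \cite{DR} on
holomorphic families of knots in a conformal $3$-manifold, which are also
families of submanifolds of codimension two. They show that the knots through a
given point form a divisor, the \emph{pinned locus}. They bound the dimension of
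a compact family by sliding pins along one of its members, and they compute an
intersection number of pinned loci by lifting a map to a blow-up. Our families
carry no complex structure, so no theorem of \cite{DR} applies to them. However,
each of these steps has a topological counterpart. For $X=\CP^2$ the dictionary
is as follows, with $N=d(d+3)/2$.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{>{\raggedright\arraybackslash}p{72mm} |
                >{\raggedright\arraybackslash}p{72mm}}
\toprule
\textbf{Families of knots} & \textbf{Families of $J$-cycles of degree $d$}\\
\midrule
pinned loci are divisors & pinned loci are zero sets of sections of one line bundle\\
Radon transform of a volume form & the Chern class $D$ of this bundle\\
pins on a member bound the dimension & pins on a curve $C$ give $D^N=0$ away from $C$\\
a blow-up computes $D^2$ & a blow-up at $C$ computes $D^N$\\
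\bottomrule
\end{tabular}
\end{table}

\subsection{Main results}

We write $c_1(A)$ for the value of $c_1(X,\omega)$ on $A\in H_2(X,\Z)$.

\begin{mainthm}[Theorem \ref{isotopy}]\label{main isotopy}
Let $(X,\omega)$ be a closed connected symplectic $4$-manifold and let
$c_1(A)>0$. Any two connected symplectic surfaces in the class $A$ are
symplectically isotopic.
\end{mainthm}

By the examples of \cite{EP}, the hypothesis cannot be weakened to $c_1(A)\ge0$.
If $X$ is K\"ahler and $A$ contains a smooth connected complex curve, that curve
represents the unique isotopy class. In particular, the symplectic isotopy
problem is settled in every degree.

\begin{mainthm}[Theorem \ref{plane}]\label{main plane}
Every symplectic surface in $\CP^2$ is symplectically isotopic to a smooth
complex curve.
\end{mainthm}

The same argument gives a statement about a single almost complex structure.

\begin{mainthm}[Theorem \ref{connected}]\label{main connected}
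Suppose that $c_1(A)>0$ and that $A$ contains a connected symplectic surface.
For a generic $\omega$-tame $J$, the space of connected embedded $J$-holomorphic
curves in the class $A$ is non-empty and connected.
\end{mainthm}

Here is the argument for $\CP^2$. Let $C$ be a smooth $J$-holomorphic curve of
degree $d$ and genus $g$. Every other $J$-holomorphic cycle of degree $d$ cuts
out an effective divisor of degree $d^2$ on $C$. These divisors form a bundle
over the Jacobian of $C$ whose fibre is a projective space of dimension
$d^2-g=N-1$. Since $H_1(\CP^2)=0$, the divisors coming from a family of cycles do
not wind around the Jacobian. Hence $D^N=0$ on every compact family that misses
$C$. On the other hand, $D^N=1$ on the family of algebraic curves, and for
dimensional reasons this number survives a generic deformation of $J$. So the
deformed family cannot miss $C$.

\begin{rmk}
Several ingredients have a history outside \cite{DR}. The index count in Lemma
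\ref{codimension} follows Taubes \cite{Tau2}. Symmetric powers and the
Abel--Jacobi map were used to count pseudoholomorphic curves by Donaldson and
Smith \cite{DS, Sm2}. The absence of winding is related to the rim tori of Ionel
and Parker \cite{IP}. The line bundle of Proposition \ref{incidence} is a version
of Brylinski's line bundle on the space of knots \cite{Br}. Pseudoholomorphic
analogues of linear systems are studied in \cite{Zh}. The total count of curves
in the class $A$ is known from the wall-crossing formula \cite{LL}. What is new
here is that one component of the moduli space carries the count, and that this
component contains every embedded curve.
\end{rmk}

\subsection{Organisation of the paper}
Section \ref{families} defines compact families of cycles and the cohomology
classes of their pinned loci. In Section \ref{geometry} we intersect a family
with a fixed curve, and prove that its degree detects whether the curve belongs
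to it. Section \ref{moduli} shows that the degree is preserved when the almost
complex structure varies. The main theorems are deduced in Section \ref{proofs}.

\section{Families of cycles}\label{families}

\subsection{Pseudoholomorphic curves}

All almost complex structures are smooth and tamed by $\omega$. Cohomology means
\v{C}ech cohomology, and dimension means covering dimension.

A \emph{simple $J$-curve} is a somewhere injective $J$-holomorphic map from a
closed connected Riemann surface, up to reparametrisation. It is determined by
its image. A \emph{$J$-cycle} is a finite sum $Z=\sum m_iC_i$ of distinct simple
$J$-curves with integers $m_i\ge1$. We regard it as a closed current and denote
its support by $|Z|$. An \emph{exceptional sphere} is a symplectic sphere of
self-intersection $-1$. We use the following standard facts; see \cite{MS, Wen}
for the first two.

\begin{itemize}
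\item[(J1)] Distinct simple $J$-curves meet in finitely many points, each with
positive local intersection number. A simple curve of genus $h$ and class $B$
satisfies $2h-2\le B^2-c_1(B)$, with equality if and only if it is embedded.
\item[(J2)] If $J_k\to J$ smoothly, a sequence of $J_k$-curves of fixed genus and
class has a subsequence converging to a stable $J$-holomorphic map of the same
arithmetic genus and class. Along it, the currents converge weakly and the
supports converge in the Hausdorff distance.
\item[(J3)] An embedded $J$-curve whose class has $c_1>0$ is Fredholm regular,
for every $J$ \cite{HLS}.
\item[(J4)] The class of an exceptional sphere contains a $J$-cycle for every
$J$, and a unique embedded $J$-curve for generic $J$. Homologous exceptional
spheres are symplectically isotopic \cite{McD, Wen}.
\item[(J5)] If $b^+(X)>1$, the Poincar\'e dual of $-c_1$ is represented by a
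possibly empty $J$-cycle for every $\omega$-compatible $J$ \cite{Tau1}.
\end{itemize}

Until Section \ref{proofs} we fix a class $A$ which contains a connected
symplectic surface and satisfies $c_1(A)>0$ and $A^2\ge0$. Put $e=A^2$. The genus
$g$ of such a surface is given by $2g-2=e-c_1(A)$. Thus
\begin{equation}\label{numbers}
e\ge2g-1,\qquad N:=\tfrac12\bigl(e+c_1(A)\bigr)=e-g+1=c_1(A)+g-1\ge1.
\end{equation}

\begin{lemma}\label{nef}
One has $b^+(X)=1$, and $A\cdot[S]\ge0$ for every exceptional sphere $S$.
\end{lemma}
\begin{proof}
Choose a compatible $J$ for which a connected symplectic surface in the class $A$
is holomorphic. By (J1) and $A^2\ge0$, the class $A$ meets every $J$-cycle
non-negatively. Now apply (J5) and (J4).
\end{proof}

Let $\M(J)$ be the space of connected embedded $J$-curves in the class $A$. By
(J3) it is a smooth manifold of dimension $2N$. For any smooth path $J_t$,
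$t\in[0,1]$, the space
\[
\M(\{J_t\})=\{(t,C)\mid C\in\M(J_t)\}
\]
is a smooth manifold of dimension $2N+1$ with boundary $\M(J_0)\sqcup\M(J_1)$.

\begin{lemma}\label{topologies}
On $\M(\{J_t\})$, weak convergence of currents together with convergence of $t$
implies smooth convergence. The same holds on $\M(J)$.
\end{lemma}
\begin{proof}
Let $(t_k,C_k)\to(t,C)$ weakly, and take a limiting stable map as in (J2). Its
cycle is $C$. So one component maps isomorphically onto $C$ and the others are
constant. The first component already has genus $g$. The others therefore form
trees of spheres, each attached at one point, which stability excludes. Hence the
limit has smooth domain and the convergence is smooth.
\end{proof}

\subsection{The incidence bundle}

\begin{df}
A \emph{compact family} is a compact metrisable space $P$ together with a cycle
$Z_p$ in the class $A$ for each $p\in P$, holomorphic for a structure that may
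depend on $p$, such that
\begin{itemize}
\item[(i)] $Z_p$ is continuous in the weak topology of currents;
\item[(ii)] $|Z_p|$ is continuous in the Hausdorff distance.
\end{itemize}
It is a \emph{family of $J$-cycles} if the $Z_p$ are pairwise distinct and
holomorphic for the same $J$. In this case we identify $p$ with $Z_p$.
\end{df}

The incidence set $I=\{(p,x)\mid x\in|Z_p|\}$ is closed in $P\times X$. We show
that it behaves like a Cartier divisor, however singular the cycles are.

\begin{prop}\label{incidence}
There exist a complex line bundle $\A$ on $P\times X$ and a continuous section
$s$ with zero set $I$, with the following property. If the boundary of an
oriented disc in $X$ misses $|Z_p|$, then the winding number of $s(p,\cdot)$
along this boundary is the intersection number of the disc with $Z_p$.
\end{prop}
\begin{proof}
Fix a Riemannian metric on $X$. Let $G$ be its Green operator, $\varpi$ the
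harmonic form Poincar\'e dual to $A$, and $\delta_p$ the current of $Z_p$. Put
$\beta_p=d^*G\delta_p$, so that $d\beta_p=\delta_p-\varpi$. The kernel of $G$ is
smooth off the diagonal. Therefore, by (i) and (ii), $\beta_p(x)$ and its
derivatives in $x$ are continuous on the complement of $I$.

Cover $P\times X$ by open products $U_i\times B_i$, where $B_i$ is a ball
containing a point $x_i$ that lies on no $|Z_p|$ with $p\in U_i$. Choose a smooth
primitive $\alpha_i$ of $\varpi$ on $B_i$. Then $d(\beta_p+\alpha_i)=\delta_p$.
So $\beta_p+\alpha_i$ is closed on the connected set $B_i\setminus|Z_p|$, and its
periods are the linking numbers with $Z_p$, which are integers. The function
\[
f_i(p,x)=\exp\Bigl(2\pi\sqrt{-1}\int_{x_i}^x(\beta_p+\alpha_i)\Bigr)
\]
is thus well defined and continuous on $(U_i\times B_i)\setminus I$.

On a small ball in $B_i\cap B_j$ write $\alpha_i-\alpha_j=d\varphi$. There
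$f_i/f_j=c(p)\exp(2\pi\sqrt{-1}\varphi(x))$, where $c$ is continuous, as one sees
by evaluating at a point off the support. So the ratios $f_i/f_j$ extend
continuously across $I$. They are the transition functions of a line bundle $\A$,
and the functions $\operatorname{dist}(x,|Z_p|)\,f_i(p,x)$ glue to a continuous
section $s$. The statement on winding numbers holds for discs inside one $B_i$ by
construction, and for all discs by subdivision.
\end{proof}

We call such a pair $(\A,s)$ an \emph{incidence bundle}. Its restriction to a
closed subfamily is again one. Everything below holds for any choice of it.

\subsection{Radon transform and pinned loci}

Slant product with $c_1(\A)\in H^2(P\times X,\Z)$ defines a map
\[
R\colon H_k(X,\Z)\to H^{2-k}(P,\Z).
\]
For a smooth family of embedded curves, $R(a)$ is obtained, up to sign, by
pulling back the Poincar\'e dual of $a$ to the universal curve and integrating
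along the fibres. So $R$ is the cohomological form of the Radon transform of
\cite{DR}. The class $D:=R([\mathrm{pt}])$ is the Chern class of
$\A|_{P\times\{x\}}$. The section $s(\cdot,x)$ of this bundle vanishes exactly on
the \emph{pinned locus} $\{p\mid x\in|Z_p|\}$.

When $b_1(X)=0$ we only need the class $D^N$. In general it has to be corrected
by the transforms of loops. Let $H=H_1(X,\Z)/\mathrm{torsion}$. The group
$H^1(P,\Z)$ is torsion-free, and its elements have square zero because they are
pulled back from the circle. Hence $R$ induces a ring homomorphism
$\Lambda^\bullet H\to H^\bullet(P,\Z)$, still denoted by $R$.

Let $\theta\in\Lambda^2H$ be the bilinear form
$(\alpha,\beta)\mapsto\langle\alpha\smile\beta,A\rangle$ on $H^1(X,\Z)$. If $C$
is a connected surface of genus $g$ in the class $A$ and $a_i,b_i$ is a
symplectic basis of $H_1(C,\Z)$, then $\theta$ is the image of
$\sum a_i\wedge b_i$. So $\theta^k/k!$ lies in $\Lambda^{2k}H$: it is the image
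of the $k$-th elementary symmetric function of the elements $a_i\wedge b_i$.

\begin{df}
The \emph{pinned class} of a compact family is
\[
\Xi=\sum_{k=0}^gD^{N-k}\,R\bigl(\theta^k/k!\bigr)\in H^{2N}(P,\Z/2).
\]
\end{df}

The definition does not refer to any surface in the class $A$. But for every $C$
as above, \eqref{numbers} gives
\begin{equation}\label{product}
\Xi=D^{e-2g+1}\prod_{i=1}^g\bigl(D+R(a_i)R(b_i)\bigr).
\end{equation}

Suppose that a compact metrisable space $P$ has an open subset $V$ which is a
$2N$-manifold, and that $\dim(P\setminus V)\le2N-2$. The cohomology of a compact
space vanishes above its dimension. So the long exact sequence of the pair shows
that $H^{2N}_c(V,\Z/2)\to H^{2N}(P,\Z/2)$ is an isomorphism. Integration over $V$
then defines a map $\int_P\colon H^{2N}(P,\Z/2)\to\Z/2$.

\begin{df}
A compact family $P$ of $J$-cycles is \emph{full} if $V=P\cap\M(J)$ is open both
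in $P$ and in $\M(J)$, and $\dim(P\setminus V)\le2N-2$. Its \emph{degree} is
$\deg P=\int_P\Xi\in\Z/2$. The empty family is full, of degree $0$.
\end{df}

By Lemma \ref{topologies}, the two topologies on $V$ agree.

\begin{ex}
The algebraic plane curves of degree $d$ form a full family $P=\CP^N$. One can
take $\A=\mathcal O(1)\boxtimes\mathcal O(d)$. Then $D$ is the hyperplane class,
$\Xi=D^N$ and $\deg P=1$: there is one curve through $N$ general points.
\end{ex}

\section{Geometry of compact families}\label{geometry}

Throughout this section $P$ is a compact family of $J$-cycles and $C\in\M(J)$.
The curve $C$ may or may not belong to $P$. We compare $P$ with a symmetric power
of the Riemann surface $C$.

\subsection{The intersection map}

Let $\mathcal U\subset\Sym^eC\times C$ be the universal divisor and $s_0$ the
canonical section of $\Uni$. Let $\eta\in H^2(\Sym^eC,\Z)$ and
$\xi(a)\in H^1(\Sym^eC,\Z)$ be the slant products of $c_1(\Uni)$ with a point and
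with $a\in H_1(C,\Z)$. For $e\ge2g-1$ the Abel--Jacobi map makes $\Sym^eC$ a
$\CP^{e-g}$-bundle over the Jacobian. The projective bundle relation, reduced
modulo $2$, reads as follows.

\begin{thrm}[Macdonald, \cite{Mac}]\label{macdonald}
If $e\ge2g-1$, then in $H^\bullet(\Sym^eC,\Z/2)$
\[
\eta^{e-2g+1}\prod_{i=1}^g\bigl(\eta+\xi(a_i)\xi(b_i)\bigr)=0.
\]
\end{thrm}

Put $Y=P\setminus\{C\}$. No cycle $Z\in Y$ has $C$ as a component, since
otherwise $Z-C$ would be a non-empty $J$-cycle of zero symplectic area. By (J1),
the intersection of $Z$ with $C$ is an effective divisor of degree $e$ on $C$. We
obtain the \emph{intersection map}
\[
\Phi\colon Y\to\Sym^eC.
\]

\begin{lemma}
The map $\Phi$ is continuous.
\end{lemma}
\begin{proof}
Surround the points of $\Phi(Z)$ by small disjoint discs in $C$. A nearby cycle
$Z'$ meets $C$ only in the interiors of these discs, because $I$ is closed. The
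degree of $\Phi(Z')$ in each disc is the winding number of $s(Z',\cdot)$ along
its boundary, and this does not change for $Z'$ close to $Z$.
\end{proof}

On $Y\times C$ consider the line bundle
\[
\B=\A\otimes(\Phi\times\id)^*\Uni^{-1}.
\]
The section $s$ and the pullback of $s_0$ both have zero set
$I_C=I\cap(Y\times C)$. Their ratio $\tau=s/s_0$ is a nowhere vanishing section
of $\B$ off $I_C$. For each $Z$, the section $\tau(Z,\cdot)$ has winding number
zero around every point of $\Phi(Z)$, since both $s$ and $s_0$ wind by the
multiplicity of that point.

\begin{lemma}\label{trivial}
The bundle $\B$ has a continuous nowhere vanishing section $\tau'$ on $Y\times C$
such that $\tau/\tau'$ has a continuous logarithm off $I_C$.
\end{lemma}
\begin{proof}
Cover $Y\times C$ by open products $U_i\times B_i$, with $B_i$ a disc, over which
$\B$ has a frame $v_i$. We may assume that there is a point $x_i\in B_i$ such
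that $U_i\times\{x_i\}$ misses $I_C$ and $\tau/v_i$ has a continuous logarithm on
$U_i\times\{x_i\}$. As the winding numbers vanish, this logarithm extends
uniquely along each punctured disc $B_i\setminus|Z|$. A path that avoids $|Z|$
also avoids the nearby supports, so the extension $\ell_i$ is jointly continuous.
Thus $\tau=\exp(\ell_i)v_i$ on $(U_i\times B_i)\setminus I_C$.

The function $\ell_i-\ell_j$ is a logarithm of $v_j/v_i$ off $I_C$. On a small
product $U\times B$ around a point of $I_C$, it differs from a continuous
logarithm of $v_j/v_i$ by a continuous function with values in
$2\pi\sqrt{-1}\,\Z$. This function is constant on each slice $B\setminus|Z|$,
because the slice is connected. Evaluating at one point of $B$ off the supports,
we see that it is constant after shrinking $U$. Hence $\ell_i-\ell_j$ extends
continuously across $I_C$.

The extensions form an additive cocycle. By a partition of unity they equal
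$\mu_i-\mu_j$ for continuous functions $\mu_i$ on $U_i\times B_i$. The sections
$\exp(\mu_i)v_i$ glue to $\tau'$, and the functions $\ell_i-\mu_i$ glue to a
logarithm of $\tau/\tau'$.
\end{proof}

\subsection{Families that miss a curve}

The next statement plays the role of the dimension bound in \cite{DR}.

\begin{prop}\label{vanishing}
If $C\notin P$, then $\Xi=0$.
\end{prop}
\begin{proof}
Here $Y=P$. By Lemma \ref{trivial}, the restriction of $\A$ to $P\times C$ is
isomorphic to $(\Phi\times\id)^*\Uni$. Taking slant products gives $D=\Phi^*\eta$
and $R(a)=\Phi^*\xi(a)$ for $a\in H_1(C,\Z)$. By \eqref{product}, the class $\Xi$
is the pullback of the left-hand side in Theorem \ref{macdonald}.
\end{proof}

\subsection{Families that contain a curve}

If $C\in P$, the map $\Phi$ is undefined at one point. We resolve it by a
blow-up, and the exceptional divisor accounts for the whole degree.

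\begin{df}
The structure $J$ is \emph{linear near $C$} if a neighbourhood of $C$ is
biholomorphic, by a map that is the identity on $C$, to a neighbourhood of the
zero section in a holomorphic line bundle $L\to C$.
\end{df}

In this case $\deg L=e\ge2g-1$, so $h^0(L)=N$ by Riemann--Roch. The curves of
$\M(J)$ close to $C$ are exactly the graphs of the small sections
$\sigma\in H^0(C,L)$.

\begin{prop}\label{degree one}
Suppose that $P$ is full, $C\in P$, and $J$ is linear near $C$. Then $\deg P=1$.
\end{prop}
\begin{proof}
A neighbourhood of $C$ in $P$ is a ball around $0$ in $H^0(C,L)$. On this ball
$\Phi(\sigma)$ is the divisor of $\sigma$, for $\sigma\ne0$. Let
$\pi\colon\widehat P\to P$ be the complex blow-up of the centre of the ball, with
exceptional divisor $E=\mathbf P(H^0(C,L))$. For $N=1$ this means that
$\widehat P=P$ and $E=\{C\}$. The map $\Phi$ extends continuously to
$\widehat\Phi\colon\widehat P\to\Sym^eC$. Accordingly, $\B$ extends to the bundle
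\[
\widehat\B=(\pi\times\id)^*\A\otimes(\widehat\Phi\times\id)^*\Uni^{-1}
\]
on $\widehat P\times C$. By Lemma \ref{trivial} it has a nowhere vanishing
section $\tau'$ off $E\times C$. Near $E\times C$ the space $\widehat P\times C$
is a manifold, in which $E\times C$ is a connected cooriented submanifold of
codimension two. By excision and the Thom isomorphism,
\[
c_1(\widehat\B)=k\,[E]\times1,
\]
where $k$ is the winding number of $\tau'$ along a meridian of $E\times C$.

To find $k$, choose a small section $\sigma$ and a point $x\in C$ with
$\sigma(x)\ne0$. The disc $\{(\lambda\sigma,x)\mid|\lambda|\le1\}$ lifts to a
disc transverse to $E\times C$. Its boundary misses $I_C$, so $\tau'$ and
$\tau=s/s_0$ have the same winding number along it. The section $s_0$ does not
vanish on the lifted disc. Thus $k$ is the winding number of $s(\lambda\sigma,x)$
along $|\lambda|=1$.

Let $w$ range over a disc in the fibre $L_x$, viewed inside $X$, whose interior
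contains all the points $\lambda\sigma(x)$. On the product of the two discs,
$s(\lambda\sigma,w)$ vanishes exactly where $w=\lambda\sigma(x)$. The function
$w-\lambda\sigma(x)$ is a homotopy equivalence from the complement of this set to
$\mathbb C\setminus\{0\}$. For fixed $\lambda$, the section $s$ winds once around
its zero, by Proposition \ref{incidence}. Hence it also winds once along the loop
$w=0$, $|\lambda|=1$, and $k=1$.

Taking slant products, we obtain
\[
\widehat\Phi^*\eta=\pi^*D-[E],\qquad \widehat\Phi^*\xi(a)=\pi^*R(a).
\]
A class of positive degree pulled back from $P$ vanishes on a neighbourhood of
$E$, so its product with $[E]$ is zero. Theorem \ref{macdonald} and
\eqref{product} now give
\[
\pi^*\Xi+[E]^N=0\quad\text{in }H^{2N}(\widehat P,\Z/2).
\]
Since $\pi$ has degree one, $\int_{\widehat P}\pi^*\Xi=\deg P$. Finally,
$\int_{\widehat P}[E]^N=1$, because $E\simeq\CP^{N-1}$ has normal bundle
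$\mathcal O(-1)$.
\end{proof}

\section{Deformations of full families}\label{moduli}

In this section we construct full families and show that their degree is
invariant under deformations of $J$. No gluing theorem is involved.

\subsection{Regular structures}

For a simple curve $C'$ of genus $h$ and class $B$, put
$\ind C'=2(c_1(B)+h-1)$. Fredholm regular simple curves of this genus and class
form a manifold of dimension $\ind C'$. We recall the transversality theorem; see
\cite[Chapter 3]{MS} and \cite[Chapter 2]{Wen}.

\begin{thrm}\label{transversality}
\begin{itemize}
\item[(i)] Let $K\subset X$ be compact. For a generic $J$ among the structures
that agree on $K$ with a given one, all simple $J$-curves not contained in $K$
are Fredholm regular.
\item[(ii)] Any two structures $J_0,J_1$ are joined by a smooth path $J_t$ with
the following property. For all prescribed classes and genera, the tuples
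$(t,C_1,\dots,C_r)$, where $0<t<1$ and the $C_i$ are distinct simple
$J_t$-curves, form a manifold of dimension $1+\sum\ind C_i$.
\end{itemize}
\end{thrm}

Part (ii) is the usual parametric statement for a possibly disconnected domain.
It applies because each $C_i$ has injective points that lie on no other $C_j$.
All these manifolds are second countable, and they are empty when the stated
dimension is negative.

\begin{df}
A structure $J$ is \emph{regular} if all simple $J$-curves of area at most
$\omega(A)$ are Fredholm regular. A \emph{regular path} is a path as in Theorem
\ref{transversality}(ii) with regular endpoints.
\end{df}

\begin{lemma}\label{adapted}
Every connected symplectic surface $C$ in the class $A$ is holomorphic for a
regular structure $J$ that is linear near $C$.
\end{lemma}
\begin{proof}
Choose $\omega$-compatible complex structures on $TC$ and on its symplectic
normal bundle $L$, and make $L$ a holomorphic line bundle. Transport the complex
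structure of the total space of $L$ to a tubular neighbourhood of $C$, by an
embedding whose differential along $C$ is the identity. The result is compatible
with $\omega$ along $C$, so it is tame near a small closed disc bundle $K$.
Extend it from there to a tame structure on $X$, and perturb it outside $K$ as in
Theorem \ref{transversality}(i).

It remains to consider a simple curve contained in $K$. Its class is $mA$ with
$m\ge1$. If its area is at most $\omega(A)$, then $m=1$, and it projects to $C$
holomorphically with degree one. So it is the graph of a section of $L$, and it
is Fredholm regular by (J3).
\end{proof}

\subsection{The codimension bound}

\begin{lemma}\label{codimension}
Let $J_t$ be a regular path and $Z=\sum_{i=1}^rm_iC_i$ a $J_t$-cycle in the class
$A$ that does not belong to $\M(J_t)$. Then $\sum\ind C_i\le2N-2$.
\end{lemma}
\begin{proof}
Let $A_i$ and $g_i$ be the class and the genus of $C_i$. If $r=1$ and $m_1=1$,
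then $C_1$ is not embedded. So $g_1<g$ by (J1), and the claim follows. We exclude
this case from now on.

By regularity $\ind C_i\ge-1$, and the index is even. Together with (J1) this
gives
\[
0\le\ind C_i\le A_i^2+c_1(A_i),\qquad A_i^2\ge c_1(A_i)+2g_i-2\ge g_i-1.
\]
Thus either $A_i^2\ge0$, or $C_i$ is an exceptional sphere. Put
\[
\Delta_i=(m_i-1)\bigl(A\cdot A_i+c_1(A_i)\bigr)+\bigl(A\cdot A_i-A_i^2\bigr).
\]
Then $\sum\Delta_i=2N-\sum\bigl(A_i^2+c_1(A_i)\bigr)$, which is even. It suffices
to show that this sum is positive.

If $C_i$ is exceptional, then $\Delta_i=m_i(A\cdot A_i+1)>0$ by Lemma \ref{nef}.
If $A_i^2\ge0$, then
\[
A\cdot A_i-A_i^2=(m_i-1)A_i^2+\sum_{j\ne i}m_j\,A_i\cdot A_j\ge0,
\]
and hence also $A\cdot A_i+c_1(A_i)\ge0$. So $\Delta_i\ge0$ for all $i$.

Suppose that every $\Delta_i$ is zero. Then the $A_i$ have non-negative squares
and are pairwise orthogonal. Moreover, $m_i>1$ is possible only if
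$A_i^2=c_1(A_i)=0$. Since $c_1(A)>0$, it follows that $r\ge2$. The intersection
form has $b^+=1$, and all $A_i$ lie in the closed forward cone determined by
$\omega$. Non-zero orthogonal vectors in this cone are null and proportional.
Hence $A^2=0$, and each $A_i$ is a positive real multiple of $A$. So each
$c_1(A_i)$ is positive, and it is even because $A_i^2=0$. This gives
$c_1(A)\ge2r\ge4$, whereas $c_1(A)=2-2g\le2$, a contradiction.
\end{proof}

\subsection{Invariance of the degree}

Fix a regular path $J_t$ and a connected component $\W$ of $\M(\{J_t\})$. Let $Q$
be the closure of $\W$ in the product of $[0,1]$ with the space of currents. Let
$Q_0$ and $Q_1$ be its fibres over $t=0$ and $t=1$.

\begin{prop}\label{cobordism}
The space $Q$ is a compact family. For $j=0,1$, the fibre $Q_j$ is a full family
of $J_j$-cycles, and $Q_j\cap\M(J_j)=\W\cap\M(J_j)$. If the incidence bundles of
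$Q_0$ and $Q_1$ are restricted from $Q$, then $\deg Q_0=\deg Q_1$.
\end{prop}
\begin{proof}
The currents in question have bounded mass, so their weak topology is metrisable.
Map $\W$ to the product of $[0,1]$, the space of currents, and the space of
closed subsets of $X$, by recording the support as well. By (J2), the closure of
the image is compact and consists of triples $(t,Z,|Z|)$ with $Z$ a $J_t$-cycle
in the class $A$. Forgetting the last entry is a continuous bijection onto $Q$,
hence a homeomorphism. So $Q$ is a compact family.

By Lemma \ref{topologies}, $\W$ is embedded in $Q$, and a point of $Q$ that lies
in $\M(\{J_t\})$ lies in $\W$. Being locally compact and dense, $\W$ is open in
$Q$. Thus $F=Q\setminus\W$ is compact and consists of cycles as in Lemma
\ref{codimension}.

Fix the classes, genera and multiplicities of the components of such a cycle;
there are countably many choices. Over $0<t<1$ the corresponding tuples of simple
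curves form a manifold of dimension at most $2N-1$. Over $t=0$ or $t=1$ they form
a manifold of dimension at most $2N-2$. The map sending a tuple to its cycle is
continuous and locally injective, so it embeds small compact neighbourhoods.
Therefore $F$ is a countable union of closed subsets, each of which embeds in one
of these manifolds. The countable sum theorem \cite[Section 1.5]{Eng} gives
\[
\dim F\le2N-1,\qquad\dim(F\cap Q_j)\le2N-2.
\]
The set $V_j=\W\cap\M(J_j)$ is open in $Q_j$ and in $\M(J_j)$. So $Q_j$ is full.

Let $\Xi$ be the pinned class of $Q$. Since $H^{2N}(F,\Z/2)=0$, it is the image
of a class $\Xi_c\in H^{2N}_c(\W,\Z/2)$. The restriction of $\Xi_c$ to $V_j$ maps
to the pinned class of $Q_j$. Hence $\deg Q_j=\int_{V_j}\Xi_c$. Now
$V_0\sqcup V_1$ is the boundary of the manifold $\W$, and a compactly supported
class on $\W$ has integral zero over the boundary.
\end{proof}

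\section{Isotopy of symplectic surfaces}\label{proofs}

We now drop the assumption $A^2\ge0$. If $c_1(A)>0$ and $A$ contains a connected
symplectic surface of genus $g$, then $A^2=c_1(A)+2g-2\ge-1$. Equality holds only
for exceptional spheres, and for these both Theorem \ref{main isotopy} and
Theorem \ref{main connected} are contained in (J4). In all other cases the
previous sections apply.

\begin{thrm}\label{isotopy}
Let $C_0$ and $C_1$ be connected symplectic surfaces in a class $A$ with
$c_1(A)>0$. Then $C_0$ and $C_1$ are symplectically isotopic.
\end{thrm}
\begin{proof}
We may assume $A^2\ge0$. By Lemma \ref{adapted}, $C_j$ is holomorphic for a
regular structure $J_j$ that is linear near $C_j$. Join $J_0$ to $J_1$ by a
regular path. Let $\W$ be the component of $\M(\{J_t\})$ that contains $(0,C_0)$,
and let $Q$ be its closure.

By Proposition \ref{degree one}, $\deg Q_0=1$. By Proposition \ref{cobordism},
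$\deg Q_1=1$. In particular, the pinned class of $Q_1$ is non-zero, and
Proposition \ref{vanishing} forces $C_1\in Q_1$. Since $C_1\in\M(J_1)$, this
means that $(1,C_1)\in\W$.

A smooth path from $(0,C_0)$ to $(1,C_1)$ in the connected manifold $\W$ is a
smooth family of embedded surfaces. Each of them is holomorphic for a tame
structure, hence symplectic.
\end{proof}

\begin{thrm}\label{plane}
Every symplectic surface in $\CP^2$ is symplectically isotopic to a smooth
complex curve.
\end{thrm}
\begin{proof}
Each component has positive area, hence positive degree. Two surfaces of positive
degree intersect, so there is only one component. If its degree is $d$, then
$c_1(A)=3d>0$. Apply Theorem \ref{isotopy} to this surface and to a smooth
complex curve of degree $d$.
\end{proof}

\begin{thrm}\label{connected}
Suppose that $c_1(A)>0$ and that $A$ contains a connected symplectic surface.
Then $\M(J)$ is non-empty and connected for generic $J$.
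\end{thrm}
\begin{proof}
We may assume $A^2\ge0$. A generic $J$ is regular. Take $C_0$ and $J_0$ as above,
and join $J_0$ to $J_1=J$ by a regular path. As before, we obtain a full family
$Q_1$ of $J$-cycles of degree $1$. Its degree is the sum of the integrals of a
compactly supported class over the components of $Q_1\cap\M(J)$. So one
component $V$ has non-zero integral.

This $V$ is a component of $\M(J)$. Its closure $\overline V$ in $Q_1$ is a full
family of degree $1$, and $\overline V\cap\M(J)=V$. By Proposition
\ref{vanishing}, $\overline V$ contains every curve of $\M(J)$. Hence $V=\M(J)$.
\end{proof}

\begin{rmk}
The assumption $c_1(A)>0$ is equivalent to $e\ge2g-1$. This is exactly the range
in which $\Sym^eC$ is a projective bundle over the Jacobian. For the tori of
\cite{EP} one has $e=2g-2$, and Theorem \ref{macdonald} is not available.
\end{rmk}

Our argument concerns embedded surfaces only. The nodal curves of a given degree
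and genus form a family of dimension smaller than $2N$, to which Proposition
\ref{vanishing} gives no access. So the following question (cf.\ \cite{Shev}) is
not answered here.

\begin{q}
Let $C\subset\CP^2$ be the image of a symplectic immersion of a connected
surface, whose only singularities are positive transverse double points. Is $C$
isotopic, through such surfaces, to a nodal complex curve?
\end{q}

\end{document}
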